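# Fourier restriction over finite fields: the four-dimensional cone, and the paraboloid beyond 10/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the remaining case of the finite field restriction conjecture for the cone in four dimensions, including the endpoint. For the three-dimensional paraboloid we reach the exponent 10/3 over every finite field of odd order, where the previous record was 32/9. Over prime fields, where the record was r > 10/3, we go strictly below 10/3. The common tool is the L² smoothing of the Radon transform that Hart and Iosevich used for sums of products.

## 1. Results

Let $F=\mathbb F_q$ with $q$ odd, and let $\chi$ be a nontrivial additive character. For $S\subset F^d$ with uniform probability measure $\sigma$, let $R^*_S(s\to r)$ be the least constant in

$$\Big\|\int_S f(\xi)\chi(x\cdot\xi)\,d\sigma(\xi)\Big\|_{\ell^r(F^d)}\le R^*_S(s\to r)\,\|f\|_{L^s(\sigma)}.$$

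The restriction problem of Mockenhaupt and Tao [MT] asks when $R^*_S(s\to r)\lesssim1$. Implied constants never depend on $q$.

**The cone.** Mockenhaupt and Tao solved the problem for the cone in $F^3$. Koh, Lee and Pham [KLP] solved it for the cone $\xi_1^2+\xi_2^2+\xi_3^2=\xi_4^2$ when $q\equiv3\pmod4$. When $q\equiv1\pmod 4$, this cone contains planes and is linearly equivalent to the cone of singular $2\times2$ matrices. The conjectured endpoint is then $R^*(3\to3)\lesssim1$. The best previous estimate I know is the Stein–Tomas bound $R^*(2\to4)\lesssim1$.

**Theorem 1.** Let $S$ be the cone of singular $2\times2$ matrices. Then $R_S^*(s\to r)\lesssim1$ if and only if $r\ge3$ and $1/s+2/r\le1$.

Together with [KLP], this proves the four-dimensional cone conjecture for all odd $q$.

**The paraboloid.** For a nondegenerate binary quadratic form $Q$, let $P_Q=\{(\xi,Q(\xi)):\xi\in F^2\}$. For $Q(\xi)=\xi\cdot\xi$ and $q\equiv3\pmod4$, Mockenhaupt and Tao conjectured $R^*(2\to3)\lesssim1$ and proved the range $r>18/5$. The best previous ranges are:

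- $r>32/9$ for general $q$, due to Lewko (see [L2], which also gives the history);
- $r>10/3$ for prime $q$, from Lewko's sharp Szemerédi–Trotter theorem [L3] (see also Miao and Xie [MX]).

For isotropic $Q$ and general $q$, the best exponent I know is $18/5$ [L1].

**Theorem 2.** Let $q$ be any odd prime power.

1. If $Q$ is anisotropic, then $R^*_{P_Q}(2\to10/3)\lesssim1$.
2. If $Q$ is isotropic, then $R^*_{P_Q}(5/2\to10/3)\lesssim1$, and $5/2$ cannot be lowered.

**Theorem 3.** There is an absolute constant $c>0$ such that, for $Q(\xi)=\xi\cdot\xi$ and all primes $q\equiv3\pmod4$,
$$R^*_{P_Q}(2\to 10/3-c)\lesssim1 .$$

The proofs of Theorems 1 and 2 are self-contained. Theorem 3 uses results stated in Section 6. I have not computed $c$, and I do not reach the conjectured exponent 3 for the paraboloid.

**Method.** Hart and Iosevich [HI] showed that averaging over the hyperplanes $x\cdot y=\rho$ is smoothing on $L^2$, with the remainder governed by lines through the origin. Identity (2) below expresses the restriction problem for the paraboloid exactly through these operators, without discarding any oscillation. For the cone, we combine the same smoothing with an operator form of Wolff's hairbrush argument [W].

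## 2. Preliminaries

The first lemma is the Hart–Iosevich estimate, with their proof.

**Lemma 4.** Let $B$ be a nondegenerate bilinear form on $F^2$ and let $\rho\ne0$. For every $h:F^2\to\mathbb C$,
$$\Big|\sum_{B(x,y)=\rho}h(x)\overline{h(y)}-q^{-1}\Big|\sum_x h(x)\Big|^2\Big|\le q^{1/2}\|h\|_2^2 .$$

*Proof.* Put $M(x,y)=1_{B(x,y)=\rho}-q^{-1}=q^{-1}\sum_{t\ne0}\chi(t(B(x,y)-\rho))$. Orthogonality in $x$ gives
$$\|Mh\|_2^2=\sum_{\substack{t,t'\neq0\\ ty=t'y'}}\chi((t'-t)\rho)\,h(y)\overline{h(y')}=q\|h\|_2^2-\sum_{k\ne0}\sum_y h(y)\overline{h(ky)}.$$
The last sum equals $(q-1)^{-1}\sum_y|\sum_{k\ne0}h(ky)|^2\ge0$. ∎

We also need the standard projective version.

**Lemma 5.** The point–hyperplane incidence matrix of $\mathbb P^n(F)$, $n\ge2$, is $I=\kappa_nJ+I_0$. Here $J$ is the all-ones matrix, $\kappa_n=\frac{q^n-1}{q^{n+1}-1}<\frac1q$, and $\|I_0\|=q^{(n-1)/2}$.

*Proof.* Counting hyperplanes through one and two points shows that $II^T$ is $q^{n-1}\mathrm{Id}$ plus a multiple of $J$. All row and column sums of $I_0$ vanish. ∎

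From now on, $S$ is either $P_Q$ (with $d=3$) or the matrix cone (with $d=4$). If $Q$ is isotropic, we change coordinates so that $Q=\xi_1\xi_2$. The *generators* of $S$ are the following $(d-2)$-dimensional flats.

- For anisotropic $Q$, there are none.
- For $Q=\xi_1\xi_2$, they are the lines in $S$ on which $\xi_1$, or $\xi_2$, is constant.
- For the cone, they are the planes $\{ab^T:a\in F^2\}$ with $b\neq0$ fixed, and $\{ab^T:b\in F^2\}$ with $a\ne0$ fixed.

The generators form two families. Members of one family are disjoint, apart from the vertex of the cone. Write $\vec U$ for the direction space of a generator $U$. The translates of $\vec U^\perp$ are the *special planes belonging to $U$*.

For $E\subset F^d$, let $m(E)$ be the largest number of points of $E$ in a special plane, or $0$ if there are no generators. Write $\hat g(\xi)=\sum_xg(x)\chi(-x\cdot\xi)$ and
$$\lambda(E)=\sup\{\|\hat g\|_{L^2(\sigma)}^2:\ \operatorname{supp}g\subset E,\ \|g\|_2=1\}.$$
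Since $|S|\ge q^{d-1}$, Plancherel gives $\lambda(E)\le q$. Our main estimate is the following.

**Proposition 6.** With $N_*=q^{(d+2)/2}$,
$$\lambda(E)\lesssim 1+q\,(|E|/N_*)^{1/2}+m(E)/q. \tag{1}$$

## 3. Proof of Proposition 6 for paraboloids

Write points of $F^3$ as $w=(\underline w,w_3)$, and put $B(x,y)=Q(x+y)-Q(x)-Q(y)$. For $v:F^3\to\mathbb C$ with $v(-\zeta)=\overline{v(\zeta)}$, define a self-adjoint operator on $\ell^2(S)$ by
$$T_vf(c)=\sum_{a\in S}v(c-a)f(a).$$

Expand $\|T_vf\|_2^2$ as a sum over $a,b,c\in S$ and substitute $w=a+b-c$. Then $c-a=b-w$ and $c-b=a-w$. The condition $c\in S$ becomes
$$B(\underline a-\underline w,\underline b-\underline w)=\rho(w),\qquad\text{where } \rho(w)=Q(\underline w)-w_3 .$$
With $h_w(a)=f(a)v(w-a)$, we obtain
$$\|T_vf\|_2^2=\sum_{w\in F^3}\ \sum_{\substack{a,b\in S\\ B(\underline a-\underline w,\,\underline b-\underline w)=\rho(w)}}h_w(a)\overline{h_w(b)}. \tag{2}$$

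**Terms with $w\notin S$.** Here $\rho(w)\ne0$. By Lemma 4, these terms contribute at most
$$q^{-1}\|f*v\|_2^2+q^{1/2}\|v\|_2^2\|f\|_2^2. \tag{3}$$

**Terms with $w\in S$.** Those with $a=w$ or $b=w$ sum to $2v(0)\langle T_vf,f\rangle-v(0)^2\|f\|_2^2$. For each line $\theta\subset F^2$ through the origin, put
$$G_w(\theta)=\sum_{a\in S:\ \underline a-\underline w\in\theta\setminus0}f(a)v(w-a).$$
The other terms sum to $\sum_{w\in S}\sum_\theta G_w(\theta)\overline{G_w(\theta^\perp)}$, where $\perp$ refers to $B$. This has modulus at most $\sum_{w,\theta}|G_w(\theta)|^2$.

Suppose $\theta$ is not isotropic. A line parallel to $\theta$ lifts to a parabola $\gamma\subset S$, whose nonzero differences are all distinct. By Cauchy–Schwarz,
$$\sum_{w\in\gamma}|G_w(\theta)|^2\le\|f\|_{\ell^2(\gamma)}^2\sum_{\zeta:\ \underline\zeta\in\theta\setminus0}|v(\zeta)|^2 .$$
Sum first over these parabolas and then over $\theta$. Altogether, the terms with $w\in S$ contribute at most
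$$2|v(0)\langle T_vf,f\rangle|+\|v\|_2^2\|f\|_2^2+\sum_{\theta\text{ isotropic}}\ \sum_{w\in S}|G_w(\theta)|^2. \tag{4}$$

**Conclusion.** Take $v=q^{-3}\widehat{1_E}$ and $\delta=|E|/q^3$. Then $v(0)=\|v\|_2^2=\delta$, and
$$\langle T_vf,f\rangle=\|f*v\|_2^2=q^{-3}\sum_{x\in E}\Big|\sum_{a\in S}f(a)\chi(x\cdot a)\Big|^2 .$$
By duality, $\mu:=\|T_v\|=\lambda(E)/q\le1$.

A line in one of the two isotropic directions $\theta$ lifts to a generator $a_0+Fe$. On this generator, $f\mapsto G_w(\theta)$ is a convolution with eigenvalues
$$\sum_{t\ne0}v(te)\chi(t\tau)=q^{-2}|\{x\in E:x\cdot e=\tau\}|-\delta\qquad(\tau\in F).$$
These have modulus at most $m(E)/q^2$, since $|E|\le q\,m(E)$. Now (2)–(4) give
$$\mu^2\le\mu/q+(q^{1/2}+3)\delta+2m(E)^2/q^4 .$$
Hence $\lambda(E)\lesssim1+q^{-1/4}|E|^{1/2}+m(E)/q$, which is (1). ∎

## 4. Proof of Proposition 6 for the cone

**Lemma 7.** Consider $L\geq1$ lines in $\mathbb P^3(F)$, with at most $m$ through any point and at most $m$ in any plane. Let $A$ be the incidence matrix of all points against these lines. Then
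$$\|A\|^2\le2\big(q+3m+\sqrt{qL}+L/q\big).$$

*Proof.* Put $D=\|A\|^2$, and let $A'$ be the incidence matrix of all planes against the lines. Two lines meet exactly when they are coplanar, so $A^TA=A'^TA'$. Put $W=AA'^T$. Then $(A^TW)(A^TW)^T=(A^TA)^3$, so
$$\|A^TW\|=D^{3/2}.$$

Let $n(x)$ count our lines through the point $x$. Then $\sum_xn(x)^2=\|A\mathbf 1\|_2^2\le DL$.

The entry $W(x,\pi)$ counts our lines $\ell$ with $x\in\ell\subset\pi$. The lines and planes through $x$ form a projective plane. Applying Lemma 5 in that plane gives $W=W_1+W_0$, where
$$W_1(x,\pi)=\kappa_2\,n(x)1_{x\in\pi},\qquad \sum_\pi W_0(x,\pi)^2\le q\,n(x),$$
and $W_0(x,\pi)=0$ unless $x\in\pi$. There are at most $2q^3$ planes, so Lemma 5 in $\mathbb P^3$ gives
$$\|W_1\|\le m+q^{-2}\|n\|_2(2q^3)^{1/2}\le m+\sqrt{2DL/q}.$$

Split the entries $(\ell,\pi)$ of $A^TW_0$ into two classes.

- If $\ell\not\subset\pi$, the entry is $W_0(\ell\cap\pi,\pi)$. The squares of these entries sum to at most $\sum_xn(x)\cdot qn(x)\le qDL$.
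- If $\ell\subset\pi$, the entry is $q+n'(\pi)-\kappa_2\sum_{x\in\ell}n(x)$, where $n'(\pi)$ counts our lines in $\pi$. Its modulus is at most $q+2m$. This part is therefore dominated entrywise by $(q+2m)A'^T$, and has norm at most $(q+2m)D^{1/2}$.

Adding the three contributions and dividing by $D^{1/2}$,
$$D\le q+3m+\sqrt{qL}+\sqrt{2DL/q}.$$
The last term is at most $D/2+L/q$. ∎

Associate to each matrix $x\in E$ its graph $\{(b,xb):b\in F^2\}$, viewed as a line in $\mathbb P^3$. Passing through a given point is a condition $xb=c$. Lying in a given plane is a condition $a^Tx=c^T$. When solvable, these conditions define special planes. So Lemma 7 applies with $m=m(E)$.

For $g$ supported on $E$, Plancherel in $a$ gives
$$\sum_{\xi\in S}|\hat g(\xi)|^2\le\sum_{[b]\in\mathbb P^1}\sum_{a\in F^2}|\hat g(ab^T)|^2=q^2\sum_{[b]}\sum_{c\in F^2}\Big|\sum_{xb=c}g(x)\Big|^2=q^2\|Ag\|_2^2.$$
Thus $\lambda(E)\le\|A\|^2/q$, which proves (1) when $|E|\le q^3$. For larger sets, use $\lambda(E)\le q$. ∎

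## 5. Proof of Theorems 1 and 2

Put $r=2(d+2)/d$, which is $10/3$ or $3$. Put $\beta=\frac12-\frac1r=\frac1{d+2}$, so that $N_*^\beta=q^{1/2}$. Let $\|g\|_{r'}=1$. By duality, the endpoint estimates say that
$$\|\hat g\|_{L^2(\sigma)}\lesssim1\ \text{ if $S$ has no generators},\qquad \|\hat g\|_{L^{r/2}(\sigma)}\lesssim1\ \text{ otherwise}.$$
As in [L1], we treat rich planes separately.

**Decomposition.** Order the points of $F^d$ by decreasing $|g|$. For $N=1,2,4,\dots$, let $g_N$ be the restriction of $g$ to the points with rank in $[N,2N)$. Then $|g_N|\le N^{-1/r'}$ and $\|g_N\|_2\le N^{-\beta}$.

For $N>N_*$, the bound $\lambda\le q$ gives $\|\hat g_N\|_{L^2(\sigma)}\le(N_*/N)^\beta$.

For $N\le N_*$, put $m_N=q^2(N/N_*)^{1/2}$. As long as some special plane $\Pi$ contains more than $m_N$ remaining points of the support of $g_N$, remove that piece and call it $g_{N,\Pi}$. By (1), the remainder $g_N'$ satisfies
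$$\|\widehat{g_N'}\|_{L^2(\sigma)}\lesssim N^{-\beta}+(N/N_*)^{1/4-\beta}.$$
Since $N_*^{1/r}=q^{d/4}\le q$, the removed pieces satisfy
$$\sum_\Pi\|g_{N,\Pi}\|_2\le N^{-1/r'}\cdot N m_N^{-1/2}\le(N/N_*)^{1/r-1/4}.$$

All these bounds are summable over dyadic $N$, because $0<\beta<1/4<1/r$. We obtain a decomposition $g=g'+\sum_\Pi g_\Pi$ with disjoint supports, where $g_\Pi$ is supported on $\Pi$ and
$$\|\widehat{g'}\|_{L^2(\sigma)}\lesssim1,\qquad\sum_\Pi\|g_\Pi\|_2\lesssim1. \tag{5}$$
If there are no generators, then $g=g'$ and Theorem 2(1) follows.

**Away from the generators.** Let $\Pi$ belong to $U$. The function $|\hat g_\Pi|$ is constant on cosets of $\vec U$, and its squared values on these cosets sum to $q^2\|g_\Pi\|_2^2$.

Each coset meets $S\setminus U$ in at most $q^{d-3}$ points. For the paraboloid, this holds because $(\xi_1,\xi_2)\mapsto(\xi_2,(\xi_2-c)\xi_1)$ is injective off $\xi_2=c$. For the cone, it holds because exactly $q$ singular matrices have a given nonzero first column. The other generators follow by symmetry. Hence
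$$\|\hat g_\Pi1_{S\setminus U}\|_{L^2(\sigma)}\le\|g_\Pi\|_2.$$
By (5), these parts total $O(1)$ in $L^2(\sigma)$, and so also in $L^{r/2}(\sigma)$.

**On the generators.** For the different planes $\Pi$ belonging to $U$, the functions $\hat g_\Pi|_U$ are multiples of distinct characters. Their moduli are at most $\|g_\Pi\|_1\le q^{2/r}\|g_\Pi\|_{r'}$. Since $\sigma(U)\le1/q$ and $r'\le r/2\le2$,
$$\int_U\Big|\sum_{\Pi}\hat g_\Pi\Big|^{r/2}d\sigma\le\frac1q\Big(\sum_\Pi q^{4/r}\|g_\Pi\|_{r'}^2\Big)^{r/4}\le\sum_\Pi\|g_\Pi\|_{r'}^{r'},$$
where the sums run over the planes belonging to $U$.

Summing over the generators in either family gives at most $1$. These generators are disjoint except at the vertex of the cone. We treat the vertex separately: $|\hat g(0)|^{3/2}/|S|\le1/q$. This proves $R^*(3\to3)\lesssim1$ for the cone and $R^*(5/2\to10/3)\lesssim1$ for the isotropic paraboloid.

**Full range and sharpness.** Interpolation with $R^*(1\to\infty)\le1$, together with monotonicity in $s$, gives the range in Theorem 1.

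The extension of the indicator of a generator has modulus comparable to $1/q$ on $q^2$ points. This forces $1/s+2/r\le1$ for both surfaces. For the cone, the extension of $1$ equals $(q^2-q)/|S|$ at every rank-one matrix. There are at least $q^3$ of these, which forces $r\ge3$. ∎

## 6. Proof of Theorem 3

Now $q=p\equiv3\pmod 4$ is prime and $Q(\xi)=\xi\cdot\xi$. Besides the Weil representation [G], we use four results.

- **Szemerédi–Trotter** [L3]. Any $M$ points and $M$ lines in $F^2$ have $O(M^{4/3}+M^2/p)$ incidences.
- **Ellenberg–Hablicsek** [EH]. Let $N<p$. Suppose $N^2$ lines in $F^3$, no $2N$ of them coplanar, each contain at least $N$ points of a set $Y$. Then $|Y|\gtrsim N^3$.
- **Weighted Balog–Szemerédi–Gowers** [BG, T]. Let $\nu$ be a symmetric probability measure on a finite group, with $\|\nu*\nu\|_2\ge\|\nu\|_2/K$ and $K\ge2$. Then there are a $K^{O(1)}$-approximate subgroup $A$ and an element $x$ such that $|A|\le K^{O(1)}\|\nu\|_2^{-2}$ and $\nu(xA)\ge K^{-O(1)}$. Here an $M$-approximate subgroup is a symmetric set $A\ni1$ such that $M$ translates of $A$ cover $A^2$.
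- **Helfgott's theorem** ([H], in the form given in [K]). For $p\ge7$, every symmetric generating set $A\ni1$ of $SL_2(F)$ satisfies $A^3=SL_2(F)$ or $|A^3|\ge|A|^{1+c_0}$, with $c_0>0$ absolute.

**Proposition 8.** There is $\varepsilon>0$ such that, for all large $p$, the condition $|E|\le p^{5/2+\varepsilon}$ implies $\lambda(E)\le p^{1-\varepsilon}$.

This implies Theorem 3. Use (1) when $|E|\le p^{5/2-\varepsilon}$, use $\lambda\le p$ when $|E|\ge p^{5/2+\varepsilon}$, and use Proposition 8 in between. We get $\lambda(E)\lesssim|E|^\vartheta$ for all $E$, with a fixed $\vartheta<2/5$. The decomposition by rank then bounds $R^*(2\to r)$ by a multiple of $\sum_{N\text{ dyadic}}N^{\vartheta/2+1/r-1/2}$. This converges for some $r<10/3$.

To prove the proposition, suppose that $|E|\le p^{5/2+\varepsilon}$ and $\lambda(E)>p^{1-\varepsilon}$. Write $X\lessapprox Y$ for $X\le p^{O(\varepsilon)}Y$, and $X\approx Y$ if this holds in both directions. We show that an extremizer has many approximate symmetries, and then that it cannot have so many.

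### 6.1 Setup

Define unitary operators on $\ell^2(F^2)$ by
$$U_tf(x)=p^{-1}\sum_\xi f(\xi)\chi(x\cdot\xi+t\,\xi\cdot\xi),\qquad W(y,e)f(\xi)=\chi(-2y\cdot\xi)f(\xi-e).$$
Put $E_t=\{x:(x,t)\in E\}$ and $P_t=U_t^*1_{E_t}U_t$. Then $\lambda(E)$ is the top eigenvalue of the positive operator $H=\sum_tP_t$. Fix a corresponding unit eigenvector $f$.

Modulo scalars, the operators $W(z)$ and $U_t$ generate the affine group $G=F^4\rtimes SL_2(F)$. Here $SL_2(F)$ acts on $z=(y,e)$ by taking linear combinations of $y$ and $e$. A bar denotes projection to $SL_2(F)$.

The factor $SL_2(F)$ lifts to the Weil representation $\omega$. In it, a unipotent subgroup acts by the multipliers $\chi(\tau\,\xi\cdot\xi)$, and a Weyl element acts by a multiple of $U_0$. An invariant vector must be supported on $\{\xi\cdot\xi=0\}=\{0\}$ and be an eigenvector of $U_0$. So **$\omega$ has no nonzero invariant vector**.

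For $\zeta=(e,\tau)\in F^2\times F$, put
$$g_t(\zeta)=U_t^*\,\chi(e\cdot x+\tau\,x\cdot x)\,U_t .$$
Each $g_t:F^3\to G$ is a homomorphism, and $g_t(e,0)=W(te,e)$ in $G$. The linear part $n_t(\tau)$ of $g_t(e,\tau)$ parametrizes the unipotent subgroup that fixes $L_t=\{(te,e):e\in F^2\}$ pointwise. These subgroups are distinct for distinct $t$.

Define $\phi(g)=|\langle gf,f\rangle|^2\in[0,1]$. This is a diagonal matrix coefficient of a unit vector for the conjugation action of $G$ on operators. Write $\check\nu(g)=\nu(g^{-1})$. For every probability measure $\nu$ on $G$, Cauchy–Schwarz gives
$$\int\phi\,d(\check\nu*\nu)\ge\Big(\int\phi\,d\nu\Big)^2. \tag{6}$$

On translations, for all $z_0\in F^4$ and $e\ne0$,
$$\sum_{z\in F^4}\phi(z)=p^2,\qquad\sum_{z\in Fe\times Fe}\phi(z_0+z)\le p. \tag{7}$$
The first formula is Parseval for the orthogonal operator basis $W(z)$. For the second, $e\cdot e\ne0$ gives $F^2=Fe\oplus e^\perp$. So we may view $f$ and $f_1=W(z_0)f$ as $p\times p$ matrices. The operators $W(z)$ with $z\in Fe\times Fe$ form an orthogonal operator basis on the first factor. The sum is therefore $p\|f_1f^*\|_{HS}^2\le p$.

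### 6.2 Many approximate symmetries

Write $\mathcal E(X)$ for the number of solutions of $a+b=c+d$ in $X$.

**Lemma 9.** There is a set $\mathcal T\subset F$ with $|\mathcal T|\gtrapprox p$ and the following property. For each $t\in\mathcal T$ there is $\Gamma_t\subset F^3$ with $|\Gamma_t|\gtrapprox p^{1/2}$ such that $\phi(g_t(\zeta))\gtrapprox1$ for all $\zeta\in\Gamma_t$.

*Proof.* We have $\sum_t\|P_tf\|_2^2=\lambda(E)$ and $\sum_t|E_t|=|E|$. So there are $\gtrapprox p$ values of $t$ with $\|P_tf\|_2\gtrapprox1$ and $|E_t|\lessapprox p^{3/2}$. Let $\mathcal T$ be the set of these values. Fix $t\in\mathcal T$ and put $k=1_{E_t}U_tf$. Then
$$\sum_s\|1_{E_s}U_sU_t^*k\|_2^2=\langle HP_tf,P_tf\rangle\ge\lambda(E)|\langle P_tf,f\rangle|^2\gtrapprox p .$$

The term $s=t$ is at most $1$. For $s\ne t$, completing the square as in [MT] gives
$$|U_sU_t^*k(x)|=|U_{s'}k(x')|,\qquad x'=\frac{x}{2(s-t)},\quad s'=\frac{-1}{4(s-t)}.$$
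This change of variables is injective. Regard $k$ as a function on $S\subset F^3$. We have shown that $p^{-3}\sum_{E'}|\hat k|^2\gtrapprox1$ for some $E'$ with $|E'|\le|E|$. By Cauchy–Schwarz,
$$\|k*k\|_2^2=p^{-3}\sum|\hat k|^4\gtrapprox p^{1/2}.$$

Dyadic pigeonholing gives a level set $X=\{h\le|k|<2h\}\subset S$ with $h^4\mathcal E(X)\gtrapprox p^{1/2}$. Note that $h^2|X|\le1$ and $|X|\lessapprox p^{3/2}$. Thus
$$K:=\mathcal E(X)/|X|^2\gtrapprox p^{1/2}(h^2|X|)^{-2}\ge p^{1/2}.$$

The zero difference contributes only $|X|^2$ to $\mathcal E(X)$. Pigeonholing again gives a symmetric set $\Delta\not\ni0$ on which $R\le1_X*1_{-X}<2R$, with $R^2|\Delta|\gtrapprox K|X|^2$. Since $R|\Delta|\le|X|^2$,
$$|\Delta|\lessapprox|X|^2/K\lessapprox p^{5/2}.$$

Apply (2) to the function $1_X$ with $v=1_\Delta$. Then $h_w$ is the indicator of $X_w=X\cap(w-\Delta)$, and $\sum_w|X_w|=|X||\Delta|$. The left side of (2) is at least
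$$\langle T_v1_X,1_X\rangle^2/|X|\ge(R|\Delta|)^2/|X|\gtrapprox K|X||\Delta|.$$

By (4), the terms with $w\in S$ contribute at most $|X||\Delta|$. For $w\notin S$, the inner sum counts incidences between $|X_w|$ points and at most $|X_w|$ distinct lines. Since $|X_w|\lessapprox p^{3/2}$, Szemerédi–Trotter shows that this count is $\lessapprox|X_w|^{4/3}$. So
$$K\sum_w|X_w|\lessapprox\sum_w|X_w|^{4/3}.$$
Jensen's inequality, with weights proportional to $|X_w|$, now gives
$$p^{3/2}(h^2|X|)^{-6}\lessapprox K^3\lessapprox\frac{\|1_X*1_\Delta\|_2^2}{|X||\Delta|}\le|X|\lessapprox p^{3/2}.$$
Hence $h^2|X|\approx1$ and $\|1_X*1_\Delta\|_2^2\approx|X|^2|\Delta|$.

Let $\pi$ be the probability measure $|U_tf|^2$, lifted to $S$. Since $\pi\ge h^21_X$, we have $\|\pi*1_\Delta\|_2^2\gtrapprox|\Delta|$. Also $|\hat\pi(\zeta)|^2=\phi(g_t(\zeta))$. By Plancherel,
$$\sum_{\zeta\in F^3}\phi(g_t(\zeta))\,\frac{|\widehat{1_\Delta}(\zeta)|^2}{p^3|\Delta|}\gtrapprox1 .$$
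The weights sum to $1$, and each is at most $|\Delta|/p^3\lessapprox p^{-1/2}$. The lemma follows. ∎

Call $t\in\mathcal T$ *flat* if at least $p^{7/15}$ elements of $\Gamma_t$ have the same last coordinate.

### 6.3 First case: at least half of $\mathcal T$ is flat

For each flat $t$, apply (6) to the elements with a common last coordinate. Their differences give translations in $L_t$. Fixing one element, we obtain $Z_t\subset L_t\setminus0$ on which $\phi\gtrapprox1$. We may take all the $Z_t$ to have the same size $n\approx p^{7/15}$. Their disjoint union $Z$ has size $\approx p^{22/15}$.

**The energy of $Z$.** View $z=(y,e)$ as a matrix with columns $y,e$. Then $Z$ lies on the matrix cone. The generators are the planes $L_t$, the plane $\{e=0\}$, and the planes $Fe\times Fe$. By construction and (7), each contains $\lessapprox p$ points of $Z$. We claim that
$$\mathcal E(Z)\lessapprox p|Z|^2. \tag{8}$$

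Let $\mathcal B$ be the polar form of the determinant. Fix $z\in Z$. For $z_1,z_2\in Z$,
$$\det(z_1+z_2-z)=\mathcal B(z_1-z,z_2-z).$$
We count the pairs for which this vanishes.

- If $z_i-z$ is nonsingular, its class in $\mathbb P^3$ determines $z_i$. By Lemma 5, there are at most $|Z|^2/p+p|Z|$ pairs with both differences nonsingular.
- If $z_1-z$ is singular and nonzero, then $z_1$ lies on one of the two generators through $z$. Also $z_2$ lies on one of the two generators through $z_1-z$. This case and the symmetric one give $\lessapprox p^2$ pairs.
- There are at most $2|Z|$ pairs with a zero difference.

Summing over $z$ proves (8).

**A family of lines.** Applying (6) twice gives $\mathbb E\,\phi(z_1-z_2+z_3-z_4)\gtrapprox1$, for independent uniform $z_i\in Z$. Fix a suitable $z_4$. For some $\alpha\gtrapprox1$, the set
$$\Lambda=\{w\in F^4:\ \mathbb E_{z\in Z}\,\phi(w+z)\ge\alpha\}$$
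then contains $z_1-z_2-z_4$ with probability $\gtrapprox1$. By Cauchy–Schwarz and (8),
$$|\Lambda|\gtrapprox|Z|^4/\mathcal E(Z)\gtrapprox p^{29/15}.$$

Associate to $w=(y,e)$ the line $\ell_w=\{(y-te,t):t\in F\}\subset F^3$. The lines $\ell_w$ in a non-horizontal plane correspond to a coset of some $Fe'\times Fe'$. By (7), no plane contains more than $p/\alpha$ lines from $\Lambda$.

The lines through a point $(x,t)$ correspond to a coset of $L_t$. Let $M(x,t)$ be the sum of $\phi$ over that coset. By (7), $\sum M=p^3$. So $Y=\{M\ge\alpha n/2\}$ satisfies
$$|Y|\lessapprox p^{38/15}.$$
By the definition of $\Lambda$, each line $\ell_w$ with $w\in\Lambda$ contains $\gtrapprox p$ points of $Y$.

Put $N=\lfloor p^{9/10}\rfloor$ and choose a random set of $N^2$ lines from $\Lambda$. The expected number in any given plane is $\lessapprox Np^{-1/30}$. By Chernoff's bound and a union bound over the $O(p^3)$ planes, some choice has no $2N$ coplanar lines. Ellenberg–Hablicsek gives $|Y|\gtrsim p^{27/10}$. Since $27/10>38/15$, this is a contradiction for small $\varepsilon$.

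### 6.4 Second case: at least half of $\mathcal T$ is not flat

We follow the flattening method of Bourgain and Gamburd [BG]. Let $\kappa>0$ be a sufficiently small absolute constant. In this subsection the constants in $O(\varepsilon)$ may depend on $\kappa$, and $\varepsilon$ is chosen last.

Call a symmetric probability measure $\nu$ on $G$ *good* if both of the following hold:

- $\phi\gtrapprox1$ on the support of $\nu$;
- $\bar\nu$ gives mass $\lessapprox p^{-1/30}$ to every coset of every proper subgroup of $SL_2(F)$.

Choose a non-flat $t\in\mathcal T$ uniformly, and then $\zeta\in\Gamma_t$ uniformly. Let $\nu_0$ be the symmetrized law of $g_t(\zeta)$. The groups $n_t(F)$ have prime order, and any two of them generate $SL_2(F)$. So, for all but at most one $t$, a given proper coset contains at most one element of $n_t(F)$. Since $7/15=1/2-1/30$, the measure $\nu_0$ is good.

**Flattening.** Suppose $\nu_j$ is good, with $\phi\ge\alpha$ on its support. By (6), $\nu_j*\nu_j$ gives mass at least $\alpha^2/2$ to $\{\phi\ge\alpha^2/2\}$. Conditioning on this set gives a good measure
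$$\nu_{j+1}\le2\alpha^{-2}\,\nu_j*\nu_j.$$

Iterate $\lceil8/\kappa\rceil$ times. If $\|\nu_j*\nu_j\|_2<p^{-\kappa}\|\nu_j\|_2$ at every step, then each step lowers the norm by a factor of at least $p^{\kappa/2}$. The final norm would be at most $p^{-4}<|G|^{-1/2}$, which is impossible. So some good $\nu$ has $\|\nu*\nu\|_2\ge p^{-\kappa}\|\nu\|_2$.

Take $A$ and $x$ from the Balog–Szemerédi–Gowers lemma. By Cauchy–Schwarz, $xA$ contains at least $\nu(xA)^2\|\nu\|_2^{-2}$ points of the support of $\nu$. Hence
$$\sum_{g\in xA}\phi(g)\ge p^{-O(\kappa)}|A|. \tag{9}$$

Since $\nu$ is good and $\kappa$ is small, $\bar A$ generates $SL_2(F)$ and $|\bar A|\ge p^{1/60}$. Also $|\bar A^3|\le p^{O(\kappa)}|\bar A|$. By Helfgott's theorem, $A_1=A^3$ projects onto $SL_2(F)$.

**A conjugate of $SL_2(F)$ lies in $A^{O(1)}$.** Let $V\subset F^4$ be the $SL_2(F)$-submodule generated by the translations in $A_1^3$. At most four of them suffice to generate it, and the orbit of each lies in $A_1^5$.

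Every matrix of rank at most one is a sum of two elements of $SL_2(F)$. So every $2\times2$ matrix is a sum of four. It follows that $V\subset A_1^{80}$.

For $a,b\in A_1$, choose $c\in A_1$ with $\bar c=\bar a\bar b$. Then $c^{-1}ab\in V$. Therefore $G_0=A_1V$ is a subgroup, it lies in $A^{243}$, and it projects onto $SL_2(F)$.

Choose $\iota\in G_0$ with linear part $-\mathrm{Id}$, and let $z_0$ be its fixed point in $F^4$. For $g\in G_0$, the element $g\iota g^{-1}\iota$ is translation by $2(gz_0-z_0)$. Since $p$ is odd, $G_0$ also contains translation by $gz_0-z_0$. So every linear part has a lift in $G_0$ that fixes $z_0$. Thus $G_0$ contains the full stabilizer $G_1$ of $z_0$, which is a conjugate of $SL_2(F)$.

**The contradiction.** Every nontrivial irreducible representation of $SL_2(F)$ has dimension at least $(p-1)/2$, and $\omega$ has no invariant vector. By Schur orthogonality, $\phi$ has mean at most $2/(p-1)$ on each coset of $G_1$. Consequently
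$$\sum_{g\in xA}\phi(g)\le\frac2{p-1}|AG_1|\le\frac{2}{p-1}|A^{244}|\le p^{O(\kappa)-1}|A|.$$
This contradicts (9) for small $\kappa$. Proposition 8, and with it Theorem 3, is proved. ∎
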